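# Dimension growth of Burnside groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free Burnside groups of sufficiently large odd exponent have a polynomial dimension growth. In particular, they have Yu's property A and are exact.

## §1 Introduction

A finitely generated group admits uniformly bounded covers with arbitrarily large Lebesgue number, but the multiplicity of these covers may be forced to increase. The rate of increase is the dimension growth of the group. It is bounded precisely when Gromov's asymptotic dimension [Gr1] is finite, and it is never faster than exponential. Dranishnikov [Dr] proved that a polynomial dimension growth implies Yu's property A, and Ozawa [Oz2] showed that a subexponential growth is enough; see also [DS]. For groups, property A is equivalent to exactness of the reduced $C^*$-algebra [Oz1], and it implies the coarse Baum–Connes conjecture [Yu].

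Property A is known for hyperbolic groups, linear groups, mapping class groups and many others; a recent list can be found in [BCGO]. The counterexamples of Gromov [Gr2] and Osajda [Os] are direct limits of hyperbolic groups. A much older family of such limits consists of the free Burnside groups
$$B(m,n)=\langle x_1,\dots,x_m\mid w^n=1\text{ for every word }w\rangle .$$
For $m\ge2$ and large odd $n$ they are infinite [NA] and nonamenable [Ad]. As far as we know, it has remained open whether they have property A, or even embed coarsely in a Hilbert space.

The closest results point in opposite directions. Sledd [Sl] proved that infinitely presented $C'(1/6)$ groups have finite asymptotic dimension, but the Burnside relations do not satisfy a classical small cancellation condition. Coulon and Gruber [CG] constructed groups of large odd exponent that contain expanders, so the law $w^n=1$ does not by itself give property A.

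In this paper we show that $B(m,n)$ has a polynomial dimension growth, and hence property A, for all sufficiently large odd $n$. The same holds for the quotient $G/G^n$ of any non-elementary torsion-free hyperbolic group $G$ (Theorem 4.3).

Informally, the argument runs as follows. Delzant and Gromov [DG] and Coulon [Co] present these groups as limits of groups $G_0\to G_1\to\cdots$ acting on uniformly hyperbolic spaces $X_j$. A generator moves the base point of $X_j$ by at most $\theta^j$, for a fixed $\theta<1$. The relations added at the $j$-th step are concentrated at a separated set of cone points.

We cut $G_j$ into sets that lift to $G_{j-1}$, by recording the last place where a geodesic leaves the neighborhood of a cone point. After a preliminary cut, the number of different records near a given element is at most exponential in $j$. A random partition pays only for the logarithm of this number, so an edge of the Cayley graph is cut with probability $O(j\theta^j)$. These probabilities are summable. Thus every finite subset of the limit can be cut cheaply into sets that lift to one fixed hyperbolic group $G_k$, and there they can be cut into bounded pieces.

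The construction of [DG] and [Co] is the only deep input. We do not treat even exponents, and we do not obtain a bounded dimension function.

**Question.** *Do the free Burnside groups of large exponent have finite asymptotic dimension?*

## §2 Dimension growth and random partitions

Every group $\Gamma$ comes with a finite symmetric generating set $S$, and its quotients are generated by the image of $S$. We write $d$ for the left-invariant word metric, $|g|=d(1,g)$, and $B_r(x)$ for a closed ball. Note that $B_r(x)$ has at most $(|S|+1)^r$ elements.

For a cover $\mathcal U$ of $\Gamma$, let $m(\mathcal U)$ be the largest number of members with a common point, and let $\operatorname{diam}\mathcal U$ be the supremum of their diameters. We write $L(\mathcal U)\ge\lambda$ if every set of diameter at most $\lambda$ lies in a member of $\mathcal U$. Following [Dr], put
$$ad_\Gamma(\lambda)=\min\{m(\mathcal U)\mid L(\mathcal U)\ge\lambda,\ \operatorname{diam}\mathcal U<\infty\}-1 .$$
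The group has a *polynomial dimension growth* if $ad_\Gamma$ is bounded above by a polynomial.

**Definition.** A random partition of a finite set $F\subset\Gamma$ has *cost at most* $\varepsilon$ if every ball $B_r(x)\subset F$ meets more than one piece with probability at most $\varepsilon r$. It is *$D$-bounded* if its pieces always have diameter at most $D$.

Costs add under refinement. If a random partition has cost at most $\varepsilon$, and we subdivide each piece by a random partition of cost at most $\varepsilon'$, then the result has cost at most $\varepsilon+\varepsilon'$.

The next construction is due to Călinescu, Karloff and Rabani [CKR]. Its use at many scales, with a summation of the costs, goes back to [FRT].

**Proposition 2.1.** *Let $F\subset\Gamma$ be finite and let $R>0$. Suppose that a function $c$ on $F$ takes at most $M$ values on $B_R(x)\cap F$ for every $x\in F$. Then $F$ has a random partition of cost at most $4(1+\ln M)/R$ in which each piece lies in the $R/2$-neighborhood of one fiber of $c$.*

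*Proof.* Choose $t\in[0,R/2]$ uniformly, and independently choose a uniformly random ordering of the fibers of $c$. Assign each point of $F$ to the first fiber at distance at most $t$ from it. This defines the partition.

Let $B_r(x)\subset F$. We may assume that $r\le R/2$, since otherwise the required bound exceeds $1$. Let $F_1,\dots,F_q$ be the fibers that meet $B_R(x)$, numbered so that the distances $a_i=d(x,F_i)$ are nondecreasing. Then $q\le M$.

Let $F_i$ be the first fiber in the random ordering among those at distance at most $t+r$ from $x$. If $a_i\le t-r$, the whole ball is assigned to $F_i$. So if the ball meets two pieces, there is an $i$ such that $a_i-r\le t<a_i+r$ and $F_i$ precedes $F_1,\dots,F_{i-1}$. For a given $i$ this has probability at most $(4r/R)(1/i)$. It remains to sum over $i$. ∎

To pass from random partitions to covers we use the Lovász local lemma, as in [GKL] and [BY]. The lemma states that finitely many events can be avoided simultaneously if each has probability at most $p$, each is independent of the family of all but at most $\Delta$ of the others, and $ep(\Delta+1)\le1$ (see [AS]).

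**Proposition 2.2.** *Suppose that every finite subset of $\Gamma$ has a $D$-bounded random partition of cost at most $1/(2\lambda)$. Then $\Gamma$ has a cover $\mathcal U$ with*
$$L(\mathcal U)\ge\lambda,\qquad \operatorname{diam}\mathcal U\le D,\qquad m(\mathcal U)\le 6D\ln(|S|+1)+12 .$$

*Proof.* Let $E\subset\Gamma$ be finite, and take such a random partition of the $\lambda$-neighborhood of $E$. Let $p(U)$ be the probability that $U$ is one of its pieces. For $x\in E$ we have
$$\sum_{U\ni x}p(U)=1,\qquad \sum_{U\supset B_\lambda(x)}p(U)\ge\tfrac12 .$$
Put $t=2D\ln(|S|+1)+4$. Select the sets $U$ independently, each with probability $1-e^{-tp(U)}\le tp(U)$. Only sets of diameter at most $D$ can be selected.

Call $x\in E$ *bad* if no selected set contains $B_\lambda(x)$, or if the number $N_x$ of selected sets containing $x$ exceeds $3t$. The first possibility has probability at most $e^{-t/2}$. Since $\mathbb E\,e^{N_x}\le e^{(e-1)t}$, the second has probability at most $e^{-t}$.

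Whether $x$ is bad depends only on the sets containing $x$. This event is therefore independent of the family of corresponding events for the points $y$ with $d(x,y)>D$. As
$$e\cdot 2e^{-t/2}(|S|+1)^D=2/e<1,$$
some selection has no bad point in $E$.

Each point of $\Gamma$ belongs to only finitely many sets of diameter at most $D$. Hence, exhausting $\Gamma$ by finite sets $E$ and passing to a subsequence, we obtain a family of sets of diameter at most $D$ with no bad point in $\Gamma$. This is the required cover. ∎

**Definition.** Let $\pi:G\to G'$ be an epimorphism, where $G$ is generated by $S$. A *lifting* of a set $P\subset G'$ is a map $\sigma:P\to G$ such that $\pi\sigma(x)=x$ for all $x\in P$, and $\sigma(xs)=\sigma(x)s$ whenever $s\in S$ and $x,xs\in P$.

**Proposition 2.3.**

1. *Let $\sigma$ be a lifting of a finite set $P$. If $\sigma(P)$ has a $D$-bounded random partition of cost at most $\varepsilon$, then so does $P$.*
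2. *If $\Gamma$ is the direct limit of epimorphisms $G_0\to G_1\to\cdots$, then every finite subset of $\Gamma$ has a lifting to $G_l$ for all large $l$.*

*Proof.* (1) Pull the partition back by $\sigma$. It remains $D$-bounded because $\pi$ is $1$-Lipschitz. If $B_r(x)\subset P$, induction on length gives $\sigma(xu)=\sigma(x)u$ for every word $u$ of length at most $r$. Thus $\sigma(B_r(x))=B_r(\sigma(x))$, and the bound on the cost is preserved.

(2) Choose preimages in $G_0$ of the points of the set. The definition requires finitely many equalities. They hold in $\Gamma$, and hence in $G_l$ for all large $l$. ∎

## §3 Towers of hyperbolic spaces

For points of a metric space $(X,d_X)$ we put
$$(x|y)_w=\tfrac12\bigl(d_X(w,x)+d_X(w,y)-d_X(x,y)\bigr).$$
The space is *$\delta$-hyperbolic* if $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta$ for all $w,x,y,z$.

In a length space, a *segment* from $w$ to $x$ means a unit speed path $\gamma:[0,L]\to X$ from $w$ to $x$ with $L\le d_X(w,x)+1$. We put $\gamma(t)=x$ for $t\ge L$. The following estimates are standard.

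**Proposition 3.1.** *Let $\gamma,\gamma'$ be segments from $w$ to $x,x'$ in a $1$-hyperbolic length space. Then*

1. *$t-1\le d_X(w,\gamma(t))\le t$ for $0\le t\le L$;*
2. *$d_X(\gamma(t),\gamma'(t))\le6$ for $0\le t\le(x|x')_w$;*
3. *$d_X(\gamma(t),\gamma'(t))\le\max\{6,\ 2d_X(x,x')+2\}$ for all $t\ge0$.*

*Proof.* For $t\le L$ we have $d_X(\gamma(t),x)\le d_X(w,x)+1-t$. This gives (1), and also $(\gamma(t)|x)_w\ge t-1$. The same holds for $\gamma'$. If $t\le(x|x')_w$, two applications of hyperbolicity give $(\gamma(t)|\gamma'(t))_w\ge t-3$, and (2) follows.

If $t\ge(x|x')_w$, then
$$d_X(\gamma(t),x)+d_X(\gamma'(t),x')\le d_X(w,x)+d_X(w,x')+2-2(x|x')_w=d_X(x,x')+2 .$$
This proves (3). ∎

**Definition.** A *tower* is a sequence of epimorphisms of finitely generated groups $G_0\to G_1\to\cdots$, together with the following data for each $j\ge1$: a length space $(\dot X_j,\dot d_j)$ with an isometric action of $G_{j-1}$, a point $o_j\in\dot X_j$, and an invariant subset $V_j\subset\dot X_j$.

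Let $K_j$ be the kernel of $G_{j-1}\to G_j$, and let $(X_j,d_j)$ be the quotient $\dot X_j/K_j$. Bars denote images in $X_j$, so that $d_j(\bar x,\bar y)=\inf_{k\in K_j}\dot d_j(x,ky)$. We require constants $0<\theta<1<A$ and $\rho\ge1000$ such that the following hold for all $j\ge1$.

* **(T1)** $X_j$ is a $1$-hyperbolic length space, and each of its points is within distance $A$ of the orbit $G_j\bar o_j$.
* **(T2)** $\dot d_j(o_j,so_j)\le\theta^j$ for $s\in S$, and $|g|\le A^j\,d_j(\bar o_j,g\bar o_j)$ for $g\in G_j$.
* **(T3)** Distinct points of $V_j$ are at distance at least $2\rho$, and $\dot d_j(o_j,V_j)\ge\rho$. The sphere of radius $\rho/2$ about any point of $\bar V_j$ is covered by at most $A^j$ closed unit balls of $X_j$.
* **(T4)** If $\dot d_j(x,V_j)\ge\rho/10$ and $k\in K_j\setminus\{1\}$, then $\dot d_j(x,kx)\ge\rho/5$.

We call the points of $\bar V_j$ *apices*. Distinct apices are at distance at least $2\rho$, and $d_j(\bar x,\bar V_j)=\dot d_j(x,V_j)$ for all $x\in\dot X_j$.

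By (T2) the stabilizer of $\bar o_j$ in $G_j$ is trivial. By (T4) the stabilizer of $o_j$ in $G_{j-1}$ is then trivial as well. We identify the two groups with these orbits. Thus $G_{j-1}\subset\dot X_j$ is the full preimage of $G_j\subset X_j$, the points of $G_j$ are at distance at least $\rho$ from the apices, and on $G_j$ we have
$$A^{-j}d\le d_j\le\theta^jd. \tag{$*$}$$

For the rest of this section we fix a tower. The letter $C$ denotes constants that depend only on $\theta$, $A$ and $|S|$, and it may change from line to line.

**Proposition 3.2.** *Let $a\in\dot X_j$ and $y\in X_j$ satisfy $d_j(\bar a,\bar V_j)\ge\rho/10$ and $d_j(\bar a,y)<\rho/10$. Then $y$ has exactly one preimage $b$ with $\dot d_j(a,b)<\rho/10$, and $\dot d_j(a,b)=d_j(\bar a,y)$.*

*Proof.* Such a preimage exists by the definition of $d_j$. If both $b$ and $kb$ qualify, then
$$\dot d_j(a,ka)\le\dot d_j(a,kb)+\dot d_j(kb,ka)<\rho/5,$$
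so $k=1$ by (T4). Hence the infimum defining $d_j(\bar a,y)$ is attained at $b$. ∎

The next proposition is a quantitative form of the usual argument that a hyperbolic group has finite asymptotic dimension [Gr1], [Ro].

**Proposition 3.3.** *For $j\ge1$, every finite set $F\subset G_j$ has a $D_j$-bounded random partition of cost at most $C\theta^j$, where $D_j=C(A^2/\theta)^j$.*

*Proof.* Put $R=(A/\theta)^j$. For $x\in F$ choose a segment $\gamma_x$ in $X_j$ from $1$ to $x$, and set
$$i(x)=\lfloor d_j(1,x)/R\rfloor,\qquad t(x)=R\max\{i(x)-2,\,0\}.$$
By (T1) there is $c(x)\in G_j$ within distance $A$ of $\gamma_x(t(x))$. Then $d_j(x,c(x))\le3R+1+A$. By $(*)$, the fibers of $c$ have word diameter at most $CA^jR$.

Fix $x\in F$ and let $y\in B_R(x)\cap F$. Then $d_j(x,y)\le R$, so $|i(y)-i(x)|\le1$, and $t(y)$ has at most three possible values. Moreover, either $t(y)=0$ or
$$t(y)\le R(i(x)-1)\le d_j(1,x)-R\le(x|y)_1 .$$
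By Proposition 3.1(2), $c(y)$ is within distance $A+6$ of $\gamma_x(t(y))$.

By $(*)$, a ball of radius $A+6$ in $X_j$ contains at most $(|S|+1)^{A^j(2A+12)}$ elements of $G_j$. So $c$ takes at most $M$ values on $B_R(x)\cap F$, where $1+\ln M\le CA^j$. Proposition 2.1 now gives a random partition of cost at most $CA^j/R=C\theta^j$. Its pieces have diameter at most $CA^jR$. ∎

The diameter $D_j$ grows with $j$, so this proposition alone says nothing about the limit group. The following is the main step.

**Proposition 3.4.** *For $j\ge1$, every finite subset of $G_j$ has a random partition of cost at most $Cj\theta^j$ all of whose pieces have liftings to $G_{j-1}$.*

*Proof.* Costs add under refinement, so by Proposition 3.3 it suffices to treat a nonempty finite set $P\subset G_j$ of word diameter at most $D_j$.

Fix $w\in P$. For each $x\in P$ choose a segment $\gamma_x$ from $w$ to $x$. Its length is at most $D_j+1$. For each apex $v$ choose a set $Q_v$ of at most $A^j$ centers of unit balls covering the sphere of radius $\rho/2$ about $v$.

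We define a time $t_x$ and a point $c(x)\in X_j$ as follows.

* If $\gamma_x$ stays at distance greater than $\rho/2$ from the apices, put $t_x=0$ and $c(x)=w$.
* Otherwise let $t_x$ be the last time at which $\gamma_x$ is within distance $\rho/2$ of the apices. Then $\gamma_x(t_x)$ is at distance exactly $\rho/2$ from a unique apex $v(x)$. Choose $c(x)\in Q_{v(x)}$ within distance $1$ of $\gamma_x(t_x)$.

*Step 1: the number of values of $c$.* Put $R=\theta^{-j}$ and fix $y\in P$. If $x\in B_R(y)\cap P$, then $d_j(x,y)\le1$ by $(*)$. By Proposition 3.1(3), the apex $v(x)$, when it is defined, is within distance $\rho/2+6$ of $\gamma_y$.

Distinct apices are at distance at least $2\rho$. Hence points of $\gamma_y$ that lie within $\rho/2+6$ of different apices are at distance at least $\rho-12\ge1$ from each other. So there are at most $D_j+2$ such apices, and $c$ takes at most
$$M=1+A^j(D_j+2)$$
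values on $B_R(y)\cap P$. Note that $1+\ln M\le Cj$.

By Proposition 2.1, $P$ has a random partition of cost at most $Cj\theta^j$ in which each piece lies within word distance $R/2$ of one fiber of $c$. It remains to show that every such piece has a lifting.

*Step 2: lifting a fiber.* Fix a value $z$ of $c$ and a preimage $\tilde z\in\dot X_j$. For $x\in c^{-1}(z)$ consider the chain
$$p_{-1}=z,\qquad p_i=\gamma_x(t_x+i)\quad(i=0,1,2,\dots).$$
Consecutive points are at distance at most $1$, and $p_i=x$ for large $i$. By the choice of $t_x$, all these points are at distance at least $\rho/2-1$ from the apices.

Proposition 3.2 therefore gives unique preimages $\tilde p_i$ with $\tilde p_{-1}=\tilde z$ and $\dot d_j(\tilde p_i,\tilde p_{i+1})\le1$. They are eventually constant. Denote the final value by $\tau(x)$. It is a preimage of $x$, so it lies in $G_{j-1}$.

We claim that
$$x,x'\in c^{-1}(z),\quad d_j(x,x')\le3\quad\Longrightarrow\quad \dot d_j(\tau(x),\tau(x'))\le11. \tag{$**$}$$
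Let $p_i'$ be the chain of $x'$. The points $p_0$ and $p_0'$ are both within distance $1$ of $z$, so $|t_x-t_{x'}|\le3$ by Proposition 3.1(1). Then Proposition 3.1(3) gives $d_j(p_i,p_i')\le8+3=11$ for all $i$.

We show by induction that $\dot d_j(\tilde p_i,\tilde p'_i)\le11$. For $i=-1$ the two points coincide. If the bound holds for $i$, then
$$\dot d_j(\tilde p_{i+1},\tilde p'_{i+1})\le13<\rho/10 .$$
By Proposition 3.2 this distance equals $d_j(p_{i+1},p'_{i+1})$, which is at most $11$. This proves $(**)$.

*Step 3: lifting a piece.* Let $U\subset P$ lie within word distance $R/2$ of $c^{-1}(z)$. For $y\in U$ choose $x_y\in c^{-1}(z)$ with $d_j(x_y,y)\le1$. Let $\sigma(y)\in G_{j-1}$ be the preimage of $y$ within distance $1$ of $\tau(x_y)$, given by Proposition 3.2.

Suppose that $y$ and $y'=ys$ lie in $U$, where $s\in S$. Then $d_j(x_y,x_{y'})\le3$, so $(**)$ gives $\dot d_j(\sigma(y),\sigma(y'))\le13$. On the other hand, $\sigma(y)s$ is a preimage of $y'$ at distance at most $\theta^j$ from $\sigma(y)$, by (T2). The uniqueness in Proposition 3.2 gives $\sigma(y')=\sigma(y)s$. Thus $\sigma$ is a lifting of $U$. ∎

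**Theorem 3.5.** *The direct limit $\Gamma$ of a tower has a polynomial dimension growth. More precisely, there are constants $C$ and $\alpha$ such that for every $\lambda\ge1$ there is a cover $\mathcal U$ of $\Gamma$ with*
$$L(\mathcal U)\ge\lambda,\qquad m(\mathcal U)\le C\lambda^\alpha,\qquad\operatorname{diam}\mathcal U\le C\lambda^\alpha .$$

*Proof.* Let $C_0$ be a constant that works in the cost bounds of Propositions 3.3 and 3.4. Fix $k\ge1$. We claim that for every $l\ge k$, each finite subset of $G_l$ has a $D_k$-bounded random partition of cost at most
$$C_0\theta^k+C_0\sum_{j=k+1}^{l}j\theta^j .$$
For $l=k$ this is Proposition 3.3. For $l>k$, first partition the set by Proposition 3.4. Lift each piece to $G_{l-1}$, apply the induction hypothesis to its image, and pull the partition back by Proposition 2.3(1). The costs add, which proves the claim.

The displayed sum is at most $C_1\theta^{k/2}$, with $C_1$ independent of $k$ and $l$. By both parts of Proposition 2.3, every finite subset of $\Gamma$ has a $D_k$-bounded random partition of cost at most $C_1\theta^{k/2}$.

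Given $\lambda\ge1$, take the least $k\ge1$ with $C_1\theta^{k/2}\le1/(2\lambda)$. Then $\theta^{-k/2}\le C\lambda$, and so
$$D_k\le C\lambda^\alpha,\qquad \alpha=\frac{2\ln(A^2/\theta)}{\ln(1/\theta)} .$$
Proposition 2.2 completes the proof. ∎

**Corollary 3.6.** *The direct limit $\Gamma$ of a tower has property A. Moreover, there are constants $C,\beta>0$ and a map $f:\Gamma\to l_2$ such that for all $x,y\in\Gamma$*
$$C^{-1}d(x,y)^\beta-C\le\|f(x)-f(y)\|\le C\,d(x,y)^{1/2} .$$

*Proof.* Property A follows from Theorem 3.5 and [Dr, Theorem 3.3].

For a random partition, the probability that $x$ and $y$ lie in the same piece is a positive definite kernel. Apply this to the partitions in the last proof and pass to a limit along an exhaustion of $\Gamma$ by finite sets. We obtain positive definite kernels $\varphi_k:\Gamma\times\Gamma\to[0,1]$ with
$$1-\varphi_k(x,y)\le C_1\theta^{k/2}d(x,y),\qquad \varphi_k(x,y)=0\ \text{ if }\ d(x,y)>D_k .$$
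The kernel $\psi=\sum_{k\ge1}\theta^{-k/4}(1-\varphi_k)$ is conditionally negative definite and vanishes on the diagonal. Hence $\psi(x,y)=\|f(x)-f(y)\|^2$ for some $f:\Gamma\to l_2$. We have $\psi\le Cd$, and $\psi(x,y)\ge\theta^{-k/4}$ whenever $d(x,y)>D_k$. Since $D_k$ is a geometric sequence, both bounds follow. ∎

## §4 Dimension growth of periodic quotients

We recall the cone-off construction from [Co]. The *cone of radius $\rho$* over a metric space $(Y,d_Y)$ is the space $Y\times[0,\rho]$ with $Y\times\{0\}$ collapsed to an apex. The distance $u$ between $(y,r)$ and $(y',r')$ is given by
$$\cosh u=\cosh r\cosh r'-\sinh r\sinh r'\cos\min\{\pi,\ d_Y(y,y')/\sinh\rho\}.$$
Each map $y\mapsto(y,r)$ is $1$-Lipschitz. The distance between $(y,\rho)$ and $(y',\rho)$ is $\mu(d_Y(y,y'))$, where $\mu$ is a concave nondecreasing function that depends only on $\rho$ and satisfies $0<\mu(t)\le t$ for $t>0$.

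Let $X$ be a length space with a family of subsets $Y$, each carrying its induced length metric $d_Y$. The *cone-off* $\dot X$ is obtained by attaching the cone over each $Y$ along $y\sim(y,\rho)$. It carries the largest pseudometric for which the maps from $X$ and from the cones are $1$-Lipschitz. We use two of its elementary properties.

* The apices are at distance $\rho$ from $X$ and at least $2\rho$ from each other. For $r<\rho$, the sphere of radius $r$ about the apex over $Y$ is $Y\times\{r\}$.
* The distance between two points of $X$ is the infimum of the lengths of finite chains in $X$ joining them. A step from $x$ to $x'$ counts as $d_X(x,x')$ or, if both points lie in some $Y$, as $\mu(d_Y(x,x'))$.

Let $G^n$ denote the subgroup generated by all $n$-th powers in $G$. Ol'shanskii [Ol] proved that $G/G^n$ is infinite when $G$ is non-elementary, torsion-free and hyperbolic, and $n$ is large and odd. We need the geometric form of this result. Below, $\theta X$ denotes $X$ with all distances multiplied by $\theta$.

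**Theorem 4.1** (Delzant–Gromov [DG], Coulon [Co]). *There are constants $\delta>0$ and $\rho\ge1000\delta$ with the following property. Let $G$ be a non-elementary torsion-free hyperbolic group. For every sufficiently large odd $n$ there are a number $\theta\in(0,1/2]$, epimorphisms $G=G_0\to G_1\to\cdots$ with direct limit $G/G^n$, and isometric actions of the groups $G_j$ on $\delta$-hyperbolic length spaces $X_j$. The space $X_0$ is a Cayley graph of $G$ whose edges have a common length $\ell\le\delta$. For every $j\ge1$ the following hold.*

1. *There are a conjugation-invariant set $H_j\subset G_{j-1}$ and subsets $Y_h\subset\theta X_{j-1}$, $h\in H_j$, with $gY_h=Y_{ghg^{-1}}$. In the length metric of $Y_h$, the element $h$ moves each point by at most $\delta$, and each orbit of $\langle h\rangle$ is $\delta$-dense.*
2. *The kernel $K_j$ of $G_{j-1}\to G_j$ is generated by the elements $h^n$, $h\in H_j$. The cone-off $\dot X_j$ of radius $\rho$ of $\theta X_{j-1}$ over the sets $Y_h$ is a length space, and $X_j=\dot X_j/K_j$.*
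3. *If $x\in\dot X_j$ is at distance at least $r$ from all apices, then every nontrivial element of $K_j$ moves $x$ by at least $\min\{2r,\rho/5\}$.*

This summarizes the inductive construction of $G/G^n$ in [Co]. The uniform hyperbolicity and (3) come from the results of that paper on small cancellation and on rotation families.

In that construction $H_j$ consists of the hyperbolic elements that are not proper powers and whose translation length is at most a fixed multiple of $\delta$. The set $Y_h$ is the cylinder of $h$, a tube about its axis whose width is a fixed multiple of $\delta$. So the two bounds in (1) hold in $X_{j-1}$ with a universal multiple of $\delta$ in place of $\delta$. They hold as stated in $\theta X_{j-1}$ because $\theta$, which does not depend on $j$, can be taken as small as we wish when $n$ is large.

**Proposition 4.2.** *After all distances are divided by $\delta$, the groups and spaces of Theorem 4.1 form a tower.*

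*Proof.* We take $\delta$ as the unit of length, so that $\delta=1$, $\rho\ge1000$ and $\ell\le1$. The properties of cones and of $\mu$ listed above are unaffected by this change of unit.

Let $S$ be the generating set that defines $X_0$, and let $V_j$ be the set of apices of $\dot X_j$. Let $\bar o_0$ be the identity vertex of $X_0$, and let $o_j$ be the image of $\bar o_{j-1}$ in $\dot X_j$. For $g\in G_j$ write $|g|_j=d_j(\bar o_j,g\bar o_j)$.

Every point of $\dot X_j$ is within distance $\rho$ of $\theta X_{j-1}$. Since $\theta\le1/2$, induction shows that the orbit of $\bar o_j$ is $2\rho$-dense in $X_j$. This gives (T1). Condition (T4) is Theorem 4.1(3) with $r=\rho/10$.

The first sentence of (T3) holds in every cone-off. The sphere of radius $\rho/2$ about an apex of $X_j$ is the image of $Y_h\times\{\rho/2\}$ for some $h$. Fix $y\in Y_h$. Since $h^n\in K_j$, Theorem 4.1(1) shows that this sphere is covered by the $n$ unit balls about the images of the points $(h^iy,\rho/2)$, $0\le i<n$. This gives the rest of (T3).

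The map $X_{j-1}\to\dot X_j$ is equivariant and $\theta$-Lipschitz. By induction, $\dot d_j(o_j,so_j)\le\theta^j\ell\le\theta^j$ for $s\in S$, which is the first part of (T2).

For the second part, consider the pseudometric
$$\Delta(x,x')=\inf_{k\in K_j}\theta\, d_{j-1}(x,kx')$$
on $X_{j-1}$. Let $y,y'\in Y_h$. By Theorem 4.1(1), $y$ is within distance $n$ of the orbit $\langle h^n\rangle y'$. Put $B=n/\mu(n)\ge1$. As $\mu$ is concave and nondecreasing,
$$\Delta(y,y')\le\min\{d_{Y_h}(y,y'),\,n\}\le B\,\mu\bigl(d_{Y_h}(y,y')\bigr).$$
Summing along chains, we get $\Delta\le B\dot d_j$ on $X_{j-1}$. Since $\Delta$ is unchanged when an argument is moved by $K_j$, it follows that $\Delta(x,x')\le B\,d_j(\bar x,\bar x')$. In particular, for $g\in G_j$,
$$\inf\{|\tilde g|_{j-1}\ \mid\ \tilde g\in G_{j-1}\text{ maps to }g\}\le(B/\theta)\,|g|_j .$$
Word length does not increase in a quotient, and $|g|=\ell^{-1}|g|_0$ on $G_0$. By induction, $|g|\le\ell^{-1}(B/\theta)^j|g|_j$ on $G_j$.

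Thus (T1)–(T4) hold with $A=\max\{2\rho,\ n,\ B/(\ell\theta)\}$. ∎

Proposition 4.2 and Theorem 3.5 give the main result.

**Theorem 4.3.** *Let $G$ be a non-elementary torsion-free hyperbolic group. For every sufficiently large odd $n$, the group $G/G^n$ has a polynomial dimension growth. In particular, for $m\ge2$ and all sufficiently large odd $n$, the free Burnside group $B(m,n)$ has a polynomial dimension growth.*

**Corollary 4.4.** *Each group $\Gamma$ in Theorem 4.3 has property A, and $C_r^*(\Gamma)$ is exact. The group embeds coarsely in a Hilbert space with a positive compression exponent, and so contains no coarsely embedded expander. It satisfies the coarse Baum–Connes conjecture, and its Baum–Connes assembly map is injective for all coefficients.*

*Proof.* Property A and the embedding are given by Corollary 3.6. Exactness follows from [HR] and [Oz1]. The coarse Baum–Connes conjecture follows from [Yu], and the injectivity from [HR] and [Hi]. ∎

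**Remark 4.5.** The bound on spheres in (T3) separates Burnside relations from the relations used in [Gr2], [Os] and [CG]. In Proposition 3.4, a sphere that needs $N$ unit balls contributes $\theta^j\ln N$ to the bound on the cost. For a cone over the axis of an element we have $N\le n$. For a cone over an expander of girth about $\theta^{-j}$, the quantity $\ln N$ is at least of the order of the girth, and this contribution does not tend to zero.
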